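\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,geometry}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}

\newcommand{\bbZ}{\mathbb Z}
\newcommand{\bbR}{\mathbb R}
\newcommand{\bbE}{\mathbb E}
\newcommand{\bbP}{\mathbb P}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\one}{\mathbf 1}
\newcommand{\eps}{\varepsilon}
\newcommand{\HS}{\mathrm{HS}}
\newcommand{\mom}[2]{[\![#1]\!]_{#2}}

\title[Localization with power-law hopping]
{A Short Proof of All-Disorder Localization for the One-Dimensional
Anderson Model with Summable Power-Law Hopping}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the Anderson model on $\bbZ$ with hopping $|n-m|^{-r}$ and an
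i.i.d.\ uniform potential of arbitrary positive strength. Jiang and Shi
recently showed that for $r>3/2$ the spectrum is almost surely pure point,
with an eigenbasis whose members satisfy $(1+|n|)^\tau\psi\in\ell^2$ for all
$\tau<r-3/2$. We give a short proof that needs neither spectral barriers nor
multi-site averaging. It covers every $r>1$ and every $\tau<r-1$.
\end{abstract}

\maketitle

\section{Introduction}

Let $H=H_{\lambda,\omega}$ act on $\ell^2(\bbZ)$ by
\begin{equation}\label{eq:model}
(Hu)(n)=\sum_{m}T(n,m)u(m)+\lambda\omega_nu(n),
\qquad T(n,m)=\one_{n\ne m}|n-m|^{-r},
\end{equation}
where the $\omega_n$ are i.i.d.\ with the uniform law on $[-1,1]$. The
parameters $r>1$ and $\lambda>0$ are fixed, so $H$ is bounded and
self-adjoint. We put
\[
\kappa=\frac{r-1}{2}>0.
\]

Hopping that decays like a power already appears in Anderson's
paper~\cite{Anderson}. At large disorder, Aizenman and Molchanov~\cite{AM}
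proved localization for all $r>1$; see~\cite{JS2} for a recent extension to
H\"older continuous laws. At weak disorder, analytical and numerical work finds
delocalized states at one band edge of a finite chain when $1<r<3/2$
\cite{Rodriguez,deMoura}. According to~\cite{deMoura}, their proportion tends
to zero as the chain grows.

Rigorous results for the whole spectrum at arbitrary disorder have relied on
the barrier method of Simon and Spencer~\cite{SS}. Jak\v{s}i\'c and
Molchanov~\cite{JM} built barriers from the gaps of periodic operators and
obtained pure point spectrum for $r>8$. Ammari and Qiu~\cite{AQ} combined these
gaps with trace-class cuts to exclude absolutely continuous spectrum for slowly
decaying kernels with multiplicative disorder. The work closest to ours is that
of Jiang and Shi~\cite{JS}, who proved localization for \eqref{eq:model} when
$r>3/2$. They select periodic barriers by auxiliary marks, eliminate them with
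the help of an inversion theorem for a factorization quasi-norm, and average
over the remaining blocks using Fisher information.

We give a proof of their theorem that uses none of these constructions. The
restriction $r>3/2$ disappears along with them.

\subsection{Main result}

Write $\langle n\rangle=1+|n|$, and let $\ell^2_\tau$ be the Hilbert space with
norm
$\|u\|_{\ell^2_\tau}^2=\sum_{n\in\bbZ}\langle n\rangle^{2\tau}|u(n)|^2$.

\begin{theorem}\label{thm:main}
Let $r>1$ and $\lambda>0$. Almost surely, the continuous spectral subspace of
$H$ is $\{0\}$, and every eigenfunction of $H$ lies in
\[
\cD:=\bigcap_{0\le\tau<r-1}\ell^2_\tau .
\]
Thus $H$ has an orthonormal eigenbasis $\{\psi_j\}\subset\cD$, and
$|\psi_j(n)|\le C_{j,\tau,\omega}\langle n\rangle^{-\tau}$ whenever
$0\le\tau<r-1$.
\end{theorem}

This contains \cite[Theorem~1.1]{JS}, which covers $r>3/2$ and $\tau<r-3/2$.
Theorem~\ref{thm:main} concerns the infinite chain and asserts no uniformity in
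the energy, so it does not exclude the exceptional band-edge states
of~\cite{Rodriguez,deMoura}.

\subsection{Main ideas of the proof}

The Simon--Wolff criterion~\cite{SW} asks for information only at almost every
energy. We may therefore average over the energy, and this bounds every
resolvent placed between two Hilbert--Schmidt operators. For $r>1$, the hopping
across a cut is a product of two such operators. Cutting the chain thus costs
only a factor with bounded fractional moments. The proof then has three steps.

First, the diagonal Green function at $x$ is a measurable function of
independent variables, so it hardly changes when the potential at a distant
site $y$ is resampled. The change is proportional to $G(y,x)^2$. Hence $G(y,x)$
tends to zero in probability, for any $\lambda>0$. This observation takes the
place of the barriers.

Second, the transmission through an interval is essentially bounded by the
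product of the transmissions through its two halves, which are independent at
fixed energy. Convergence to zero therefore improves to a power law, outside a
small set of energies.

Third, we insert an interval of length $L$ between the origin and the region
$x\ge4L$. This improves any known decay exponent of the Green function by
$\kappa/2$, until direct hopping from the origin dominates. Finitely many
repetitions give the weighted bound.

Several tools are borrowed. The Laplace factorization of a cut is that of
\cite[Section~2.4]{JS}. The averaging bound is a weaker form of
\cite[Lemma~3.1]{AENSS}, a paper that also uses resampling. Bounds at almost
every energy were combined with the Simon--Wolff criterion in Kritchevski's
work on the hierarchical model~\cite{K}. The second step is a simple instance
of multiscale induction~\cite{FS}, run with fractional moments~\cite{AM}.
Apart from textbook analysis, the only result we use without proof is the
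rank-one theorem of Simon and Wolff, stated below as Theorem~\ref{thm:SW}.

\subsection{Organization of the paper}

Section~\ref{sec:prelim} states the averaging bound and factors the hopping.
Section~\ref{sec:transmission} contains the first two steps, and
Section~\ref{sec:green} the third. Theorem~\ref{thm:main} is deduced in
Section~\ref{sec:localization}. Appendix~\ref{app:averaging} proves the
averaging bound.

\section{Notation and key estimates}\label{sec:prelim}

\subsection{Notation and conventions}

\begin{itemize}
\item Intervals of sites, such as $[a,b)$, are understood as subsets of $\bbZ$.
For $X\subset\bbZ$, $P_X$ is the coordinate projection onto $\ell^2(X)$, and
$H_X$ is the compression of $H$ to that space. The operator norm is
$\|\cdot\|$ and the Hilbert--Schmidt norm is $\|\cdot\|_{\HS}$.

\item For $E\in\bbR$ and $\eta>0$, we write $G_X=(H_X-E-i\eta)^{-1}$, extended
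by zero so that $G_X=P_XG_XP_X$, and we set $G=G_\bbZ$. Since $H$ is real and
symmetric, $G_X(x,y)=G_X(y,x)$. If $U$ is the disjoint union of $X$ and $Y$,
the resolvent identity reads
\begin{equation}\label{eq:resolvent}
P_XG_U=G_X-G_XTP_YG_U,\qquad G_UP_X=G_X-G_UP_YTG_X .
\end{equation}

\item We treat $E$ as a random variable, independent of $\omega$, with the
Cauchy law $\nu(dE)=dE/(\pi(1+E^2))$. The symbols $\bbP$ and $\bbE$ refer to
all random variables, including $E$, while $\bbE_\omega$ is the expectation at
fixed $E$. \emph{Deterministic} means depending on neither $\omega$ nor $E$.

\item For a random scalar, vector or operator $V$ and $0<s<1$, we set
$\mom{V}{s}=(\bbE\|V\|^s)^{1/s}$. This is nondecreasing in $s$, and
\begin{equation}\label{eq:moments}
\mom{V+W}{s}^s\le\mom{V}{s}^s+\mom{W}{s}^s,\qquad
\mom{VW}{s/2}\le\mom{V}{s}\mom{W}{s}.
\end{equation}
The second bound is Cauchy--Schwarz and requires no independence.

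\item Constants $C$ never depend on $\eta$, on the length scale, or on the
Hilbert--Schmidt operators being tested.
\end{itemize}

\subsection{Averaging over the energy}

The following bound is proved in Appendix~\ref{app:averaging}.

\begin{lemma}\label{lem:average}
Let $0<s<1$, $X\subset\bbZ$ and $\eta>0$. If $A_1,A_2$ are deterministic
Hilbert--Schmidt operators from $\ell^2(\bbZ)$ into Hilbert spaces, then
\[
\mom{A_1G_XA_2^*}{s}\le C_s\|A_1\|_{\HS}\|A_2\|_{\HS},
\]
where $C_s$ depends on $s$ alone.
\end{lemma}

\subsection{Factorization across spatial cuts}

For $c\in\bbZ$, consider the cut between the sites $c-1$ and $c$, and let
$d_c(x)=|x-c+\frac12|$ be the distance from $x$ to it. Define
$F_c:\ell^2(\bbZ)\to L^2(0,\infty)$ by
\[
(F_c\delta_x)(t)=\Gamma(r)^{-1/2}\,t^{(r-1)/2}e^{-td_c(x)} .
\]
Euler's integral gives
$\langle F_c\delta_x,F_c\delta_y\rangle=(d_c(x)+d_c(y))^{-r}$. In particular,
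$\|F_c\delta_x\|^2=(2d_c(x))^{-r}\le1$. Summing over $x$ and using $r>1$, we
find that $\|F_c\|_{\HS}\le C$ and
\begin{equation}\label{eq:tail}
\|F_cP_X\|_{\HS}\le C\min\bigl\{d^{-\kappa},\,|X|^{1/2}d^{-r/2}\bigr\}
\qquad\text{if }d_c\ge d\ge1\text{ on }X .
\end{equation}
If the cut separates $x$ from $y$, then $d_c(x)+d_c(y)=|x-y|$. Therefore
\begin{equation}\label{eq:cut}
P_XTP_Y=P_XF_c^*F_cP_Y
\qquad\text{if $X$ and $Y$ lie on opposite sides of the cut.}
\end{equation}

\section{Transmission through an interval}\label{sec:transmission}

The \emph{transmission} through a finite interval $I=[a,b)$ is
\[
g(I):=\|F_bG_IF_a^*\|,\qquad\text{and we write }g_L:=g([0,L)).
\]
At fixed $E$ and $\eta$, it is a function of $(\omega_n)_{n\in I}$ whose law
depends only on $|I|$.

\subsection{Decay without a rate}

\begin{lemma}\label{lem:resample}
Let $U=[0,\infty)$ and fix $x\in U$. Then $\bbE|G_U(y,x)|^{1/2}\to0$ as
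$(y,\eta)\to(\infty,0)$.
\end{lemma}

\begin{proof}
Put $m_\eta=G_U(x,x)$. For each $\omega$ this is the Borel transform of a
probability measure, so it has a finite limit $m_0$ as $\eta\downarrow0$ for
almost every $E$. Lemma~\ref{lem:average} bounds $\bbE|m_\eta|^{3/4}$ uniformly
in $\eta$. By uniform integrability, $\bbE|m_0|^{1/2}<\infty$ and
$\bbE|m_\eta-m_0|^{1/2}\to0$.

Let $\eps>0$. Choose a bounded measurable function $f$ of $E$ and finitely many
$\omega_n$ such that $\bbE|m_0-f|^{1/2}<\eps$. Then
$\bbE|m_\eta-f|^{1/2}<\eps$ for all small $\eta$. Now replace $\omega_y$ by an
independent copy $\omega_y'$, and mark the resulting quantities with a prime.
The pair $(m_\eta',f')$ has the same law as $(m_\eta,f)$, and $f'=f$ when $y$
is large. Hence
\[
\bbE|m_\eta-m_\eta'|^{1/2}<2\eps
\qquad\text{for all large $y$ and all small $\eta$.}
\]
With $t=\lambda(\omega_y'-\omega_y)$, the rank-one resolvent formula gives
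\[
G_U(y,x)^2=(m_\eta-m_\eta')\bigl(t^{-1}+G_U(y,y)\bigr).
\]
Since $\lambda>0$, the variable $t$ has a bounded density, and so
$\bbE|t|^{-1/2}\le C$. Also $\bbE|G_U(y,y)|^{1/2}\le C$ by
Lemma~\ref{lem:average}. Taking fourth roots of absolute values and applying
Cauchy--Schwarz, we obtain $\bbE|G_U(y,x)|^{1/2}\le C\sqrt\eps$.
\end{proof}

\begin{lemma}\label{lem:initial}
We have $\mom{g_L}{1/4}\to0$ as $(L,\eta)\to(\infty,0)$.
\end{lemma}

\begin{proof}
Split $U=[0,\infty)$ into $I=[0,L)$ and $R=[L,\infty)$. For $X\in\{I,R\}$, let
$K_X=F_LP_XG_UP_IF_0^*$. By \eqref{eq:resolvent},
$G_I=P_IG_UP_I+G_ITP_RG_UP_I$, so \eqref{eq:cut} gives
\[
F_LG_IF_0^*=K_I+(F_LG_IF_L^*)K_R .
\]
As $\mom{F_LG_IF_L^*}{1/2}\le C$, it suffices by \eqref{eq:moments} to show
that $\mom{K_X}{1/2}\to0$. Fix $n\ge1$, let $L>n$, and discard the columns of
$F_0$ and $F_L$ at distance greater than $n$ from their respective cuts.
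Lemma~\ref{lem:average} and \eqref{eq:tail} control the error:
\[
\bbE\|K_X\|^{1/2}\le Cn^{-\kappa/2}
+\sum_{0\le x<n}\ \sum_{L-n\le y<L+n}\bbE|G_U(y,x)|^{1/2}.
\]
The sum has $2n^2$ terms and tends to zero by Lemma~\ref{lem:resample}. Since
$n$ is arbitrary, the claim follows.
\end{proof}

\subsection{Doubling the interval}

\begin{lemma}\label{lem:doubling}
Let $L\ge1$, $I=[0,L)$ and $J=[L,2L)$. There is a random variable $Z_L\ge0$
with $\mom{Z_L}{1/2}\le C$ such that
\begin{equation}\label{eq:doubling}
g_{2L}\le Z_L\bigl(g(I)g(J)+L^{-\kappa}\bigr)^{3/4}.
\end{equation}
\end{lemma}

\begin{proof}
Let $U=I\cup J$. The two identities in \eqref{eq:resolvent}, followed by
\eqref{eq:cut}, give
\begin{align*}
P_JG_UP_I&=-G_JTP_IG_UP_I=-G_JT\bigl(G_I-P_IG_UP_JTG_I\bigr)\\
&=-G_JF_L^*\bigl(1-F_LP_IG_UP_JF_L^*\bigr)F_LG_I .
\end{align*}
Insert this into $G_U=P_JG_UP_I+P_IG_U+P_JG_UP_J$, and multiply by $F_{2L}$ on
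the left and by $F_0^*$ on the right. We get
$g_{2L}\le Z_L(g(I)g(J)+L^{-\kappa})$ with
\[
Z_L:=1+g_{2L}+\|F_LP_IG_UP_JF_L^*\|
+L^\kappa\|F_{2L}P_IG_UF_0^*\|+L^\kappa\|F_{2L}P_JG_UP_JF_0^*\|.
\]
We also have $g_{2L}\le Z_L$, and a weighted geometric mean of the two bounds is
\eqref{eq:doubling}. By \eqref{eq:tail}, both $\|F_{2L}P_I\|_{\HS}$ and
$\|F_0P_J\|_{\HS}$ are at most $CL^{-\kappa}$. Lemma~\ref{lem:average}
therefore gives $\mom{Z_L}{1/2}\le C$.
\end{proof}

\begin{proposition}\label{prop:transmission}
For every $\eps>0$ there are $\eta_0>0$ and $C_\eps<\infty$ with the following
property. For each $0<\eta\le\eta_0$, there is a Borel set
$\cE_\eta\subset\bbR$ such that $\nu(\cE_\eta^c)\le\eps$ and
\[
\mom{\one_{\cE_\eta}(E)\,g_L}{1/8}\le C_\eps L^{-\kappa/2},
\qquad L=1,2,4,8,\ldots
\]
\end{proposition}

\begin{proof}
Set
\[
\rho=2^{-\kappa/16},\qquad a_k(E)=\bbE_\omega\,g_{2^k}^{1/8},\qquad
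M_k(E)=\bigl(\bbE_\omega Z_{2^k}^{1/2}\bigr)^{1/4}.
\]
By Jensen's inequality, $\int M_k\,d\nu\le C_0$ for all $k$ and $\eta$. Raise
\eqref{eq:doubling} to the power $1/8$ and apply H\"older's inequality in
$\omega$, with exponents $4$ and $4/3$. At fixed $E$, the variables $g(I)$ and
$g(J)$ are independent and have the same law, so
\begin{equation}\label{eq:recursion}
a_{k+1}\le M_k\bigl(a_k^2+\rho^{2k}\bigr)^{3/4}.
\end{equation}

Choose $K$ with $C_0K^{-1}\sum_{j\ge0}\rho^{j/2}\le\eps/2$, and let
$\theta=(\rho/(2K))^2$. By Lemma~\ref{lem:initial}, there are $k_0$ and
$\eta_0$ such that $\rho^{k_0}\le\theta$ and
$\int a_{k_0}\,d\nu\le\eps\theta/2$ for all $\eta\le\eta_0$. By Markov's
inequality, the set
\[
\cE_\eta:=\bigl\{E:\ a_{k_0}(E)\le\theta,\quad
M_{k_0+j}(E)\le K\rho^{-j/2}\text{ for all }j\ge0\bigr\}
\]
satisfies $\nu(\cE_\eta^c)\le\eps$. On this set, $a_{k_0+j}\le\theta\rho^j$ for
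all $j\ge0$. Indeed, the bound holds for $j=0$, and if it holds for $j$, then
\eqref{eq:recursion} gives
\[
a_{k_0+j+1}\le K\rho^{-j/2}\bigl(2\theta^2\rho^{2j}\bigr)^{3/4}
\le2K\theta^{3/2}\rho^{j}=\theta\rho^{j+1}.
\]
Since $\rho^8=2^{-\kappa/2}$, integration over $\cE_\eta$ proves the claim for
$L\ge2^{k_0}$. Lemma~\ref{lem:average} covers the finitely many smaller scales.
\end{proof}

\section{Fractional moments of the Green function}\label{sec:green}

Fix $\eps>0$, and take $\eta_0$ and $\cE_\eta$ from
Proposition~\ref{prop:transmission}. Constants may now depend on $\eps$. For
$0<\eta\le\eta_0$, put
\begin{equation}\label{eq:u}
u=\one_{\cE_\eta}(E)\,G\delta_0,\qquad Q_L=P_{\{|x|\ge L\}} .
\end{equation}

\begin{proposition}\label{prop:decay}
For every $0\le\beta<r-\frac12$ there are $s\in(0,\frac18]$ and $C<\infty$ such
that
\begin{equation}\label{eq:decay}
\mom{AQ_Lu}{s}\le CL^{-\beta}\|A\|_{\HS}
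\end{equation}
for all $0<\eta\le\eta_0$, all $L=2^k$ with $k\ge0$, and all deterministic
Hilbert--Schmidt operators $A$ from $\ell^2(\bbZ)$ into a Hilbert space.
\end{proposition}

\begin{proof}
For $\beta=0$ this follows from Lemma~\ref{lem:average}. Assume that
\eqref{eq:decay} holds for a pair $(\beta,s)$. We show that it holds for
$(\beta',s/4)$ whenever
\begin{equation}\label{eq:gain}
\beta'\le\beta+\frac\kappa2\qquad\text{and}\qquad\beta'<r-\frac12 .
\end{equation}
Finitely many such steps prove the proposition.

The scales $1$ and $2$ are covered by Lemma~\ref{lem:average}, and the law of
$u$ is invariant under the reflection $x\mapsto-x$. It is therefore enough to
prove, for $L=2^k$, that
\begin{equation}\label{eq:goal}
\mom{AP_Ru}{s/4}\le CL^{-\beta'}\|A\|_{\HS},\qquad R=[4L,\infty).
\end{equation}

\smallskip
\noindent\emph{Step 1. Inserting an interval.}
Let $I=[3L,4L)$ and $U=I\cup R$. Write $P_{U^c}u=v+w$, where
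\[
v=(1-Q_L)u,\qquad w=P_{U^c}Q_Lu .
\]
Since $0\notin U$, the first identity in \eqref{eq:resolvent}, applied to
$\bbZ=U\cup U^c$, gives $P_Uu=-G_UT(v+w)$. The second, applied to $U=I\cup R$,
gives $P_RG_U=P_RG_UP_R(1-TG_I)$. We use the latter in the term containing
$w$, and factor each $T$ by \eqref{eq:cut}:
\[
-P_Ru=P_RG_UF_{2L}^*F_{2L}v
+P_RG_UP_RF_{4L}^*\bigl(F_{4L}w-F_{4L}G_IF_{3L}^*F_{3L}w\bigr).
\]
By \eqref{eq:tail}, $\|F_{2L}P_U\|_{\HS}\le CL^{-\kappa}$. Hence
Lemma~\ref{lem:average} and \eqref{eq:moments} yield
\begin{equation}\label{eq:three}
\mom{AP_Ru}{s/4}\le C\|A\|_{\HS}
\Bigl(L^{-\kappa}\mom{F_{2L}v}{s}+\mom{F_{4L}w}{s}
+\mom{g(I)F_{3L}w}{s/2}\Bigr).
\end{equation}

\smallskip
\noindent\emph{Step 2. The terms containing $w$.}
Apply \eqref{eq:decay} to the operators $F_{4L}P_{U^c}$ and $F_{3L}P_{U^c}$,
whose Hilbert--Schmidt norms are at most $CL^{-\kappa}$ and $C$, respectively.
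This gives
\[
\mom{F_{4L}w}{s}\le CL^{-\beta-\kappa},\qquad
\mom{F_{3L}w}{s}\le CL^{-\beta}.
\]
The vector $w$ vanishes when $E\notin\cE_\eta$, and $g(I)$ has the law of $g_L$
at fixed $E$. Since $s\le\frac18$, Proposition~\ref{prop:transmission} and
\eqref{eq:moments} give
\[
\mom{g(I)F_{3L}w}{s/2}\le CL^{-\beta-\kappa/2}.
\]

\smallskip
\noindent\emph{Step 3. The term containing $v$.}
The set $\{|x|<L\}$ consists of the origin and the shells
$S_j=\{2^j\le|x|<2^{j+1}\}$, $0\le j<k$. By \eqref{eq:tail},
$\|F_{2L}P_{S_j}\|_{\HS}\le C2^{j/2}L^{-r/2}$. Thus \eqref{eq:decay} at scale
$2^j$ gives
\[
\mom{F_{2L}P_{S_j}u}{s}\le CL^{-r/2}2^{j(1/2-\beta)}
\le CL^{-r/2}\bigl(1+L^{1/2-\beta}\bigr).
\]
The origin contributes at most $CL^{-r/2}$, by Lemma~\ref{lem:average}. Adding
these $k+1$ terms by \eqref{eq:moments}, and using $\kappa+\frac r2=r-\frac12$,
we obtain
\[
L^{-\kappa}\mom{F_{2L}v}{s}
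\le C(k+1)^{1/s}\bigl(L^{1/2-r}+L^{-\beta-2\kappa}\bigr).
\]
By \eqref{eq:gain}, each of the three terms in the parentheses in
\eqref{eq:three} is at most $CL^{-\beta'}$. This proves \eqref{eq:goal}.
\end{proof}

\section{Spectral localization}\label{sec:localization}

\begin{proposition}\label{prop:solution}
For almost every $\omega$ there is a Lebesgue-null Borel set
$N_\omega\subset\bbR$ such that, for $E\notin N_\omega$, the operator $H-E$ is
injective and the equation $(H-E)\phi=\delta_0$ has a solution
$\phi_E\in\cD$.
\end{proposition}

\begin{proof}
Fix $0\le\tau<r-1$ and $\eps>0$, and choose $\beta$ with
$\tau+\frac12<\beta<r-\frac12$. Apply Proposition~\ref{prop:decay} with $L=2^j$
and $A=P_{S_j}$, where $S_j$ is the shell defined above. Since
$\|P_{S_j}\|_{\HS}=2^{(j+1)/2}$, the vector \eqref{eq:u} satisfies
\[
\bbE\|u\|_{\ell^2_\tau}^s
\le\bbE|u(0)|^s+C\sum_{j\ge0}2^{js(\tau+1/2-\beta)}\le C_\eps,
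\qquad 0<\eta\le\eta_0 .
\]
Consequently $\bbP(\|G\delta_0\|_{\ell^2_\tau}>M)\le\eps+C_\eps M^{-s}$ for
these $\eta$ and all $M>0$. By Fatou's lemma,
\[
\bbP\Bigl(\liminf_{n\to\infty}
\|(H-E-i/n)^{-1}\delta_0\|_{\ell^2_\tau}>M\Bigr)\le\eps+C_\eps M^{-s}.
\]
Letting first $M\to\infty$ and then $\eps\to0$, we see that the lower limit is
almost surely finite. The measure $\nu$ is equivalent to Lebesgue measure. By
Fubini's theorem, for almost every $\omega$ there is a null Borel set
$N_\omega$ outside which the lower limit is finite for all rational
$\tau\in[0,r-1)$. We add to $N_\omega$ the countably many eigenvalues of $H$.

Let $E\notin N_\omega$, and fix such a $\tau$. Along some sequence $\eta\to0$,
the vectors $G\delta_0$ are bounded and converge weakly in $\ell^2_\tau$, hence
also weakly in $\ell^2$. Since $(H-E)G\delta_0=\delta_0+i\eta G\delta_0$, the
limit $\phi_E\in\ell^2_\tau$ solves $(H-E)\phi_E=\delta_0$. As $H-E$ is
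injective, $\phi_E$ does not depend on $\tau$. Thus $\phi_E\in\cD$.
\end{proof}

We now quote the classical rank-one result. It is often stated for a cyclic
vector; the form below follows by restriction to the cyclic subspace.

\begin{theorem}[Simon--Wolff \cite{SW}]\label{thm:SW}
Let $H$ be a bounded self-adjoint operator and $e$ a unit vector. For
$t\in\bbR$, let $\mu_t$ be the spectral measure of $e$ for
$H_t=H+t|e\rangle\langle e|$.
\begin{enumerate}
\item[(i)] If $N$ is a Lebesgue-null Borel set, then $\mu_t(N)=0$ for
Lebesgue-almost every $t$.
\item[(ii)] If $\int(\xi-E)^{-2}\mu_0(d\xi)<\infty$ for Lebesgue-almost every
$E$, then $\mu_t$ is pure point for Lebesgue-almost every $t$.
\end{enumerate}
\end{theorem}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Call a self-adjoint operator on $\ell^2(\bbZ)$ \emph{good at $x$} if the
spectral measure of $\delta_x$ is pure point and every eigenfunction $\psi$
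with $\psi(x)\ne0$ lies in $\cD$. The event that $H$ is good at $x$ is
measurable for the completed law of $\omega$. Indeed, the first condition is
Borel by Wiener's theorem. The set where the second fails is the projection of
a Borel set of triples $(\omega,E,\psi)$, and hence is analytic.

Fix $\omega$ as in Proposition~\ref{prop:solution}, and take $e=\delta_0$. For
$E\notin N_\omega$, the spectral theorem gives
$\int(\xi-E)^{-2}\mu_0(d\xi)=\|\phi_E\|^2<\infty$. By Theorem~\ref{thm:SW}, for
almost every $t$ the measure $\mu_t$ is pure point and $\mu_t(N_\omega)=0$.
Take such a $t$, and suppose that $H_t\psi=E\psi$ with $\psi(0)\ne0$. Then
$\mu_t(\{E\})>0$, so $E\notin N_\omega$. From $(H-E)\psi=-t\psi(0)\delta_0$ and
the injectivity of $H-E$, we conclude that
\[
\psi=-t\psi(0)\phi_E\in\cD .
\]
Hence $H_t$ is good at $0$ for almost every $t$.

Passing from $H$ to $H_t$ replaces $\omega_0$ by $\omega_0+t/\lambda$. For
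almost every $(\omega_n)_{n\ne0}$, Proposition~\ref{prop:solution} applies to
at least one value of $\omega_0$, and therefore $H$ is good at $0$ for almost
every value of $\omega_0$. By Fubini's theorem, $H$ is almost surely good at
$0$. By translation invariance, it is almost surely good at every $x\in\bbZ$.

On this event every $\delta_x$ belongs to the pure point subspace, so the
continuous subspace is trivial. Every eigenfunction is nonzero at some site,
and so lies in $\cD$. Finally,
$|\psi(n)|\le\|\psi\|_{\ell^2_\tau}\langle n\rangle^{-\tau}$.
\end{proof}

\appendix
\section{Proof of the averaging estimate}\label{app:averaging}

\begin{proof}[Proof of Lemma~\ref{lem:average}]
We fix $\omega$ and integrate over $E$ only. The scalar case is the usual proof
of Kolmogorov's inequality for conjugate functions. For a unit vector
$f\in\ell^2(X)$, the function
\[
m(\zeta)=-i\langle f,(H_X-\zeta-i\eta)^{-1}f\rangle
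\]
is analytic and bounded on the closed upper half-plane and has positive real
part there. (Inner products are linear in the second entry.) Thus
$\operatorname{Re}(m^s)$ is a bounded harmonic function, and it dominates
$\cos(\pi s/2)|m|^s$. Since $\nu$ is the Poisson kernel at $i$,
\[
\cos(\pi s/2)\int|m|^s\,d\nu\le\operatorname{Re}\bigl(m(i)^s\bigr)\le1 .
\]
Polarization for unit vectors, followed by scaling, gives
\begin{equation}\label{eq:scalar}
\int|\langle f,G_Xh\rangle|^s\,d\nu\le C_s\|f\|^s\|h\|^s,
\qquad f,h\in\ell^2(\bbZ).
\end{equation}

We pass to operators by a standard Gaussian randomization. Since
$\|G_X\|\le\eta^{-1}$, we may assume by approximation that $A_1$ and $A_2$ map
into finite-dimensional spaces. Let $\gamma_1,\gamma_2$ be independent standard
complex Gaussian vectors in these spaces, with expectation $\mathbf E$. By
unitary invariance, $\mathbf E|\langle\gamma_j,v\rangle|^s=c_s\|v\|^s$, where
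$c_s>0$ does not depend on the dimension. Let $M=A_1G_XA_2^*$, and choose a
unit vector $v$ with $\|M^*v\|=\|M\|$. Then
\[
\mathbf E|\langle\gamma_1,M\gamma_2\rangle|^s
=c_s\,\mathbf E\|M\gamma_2\|^s
\ge c_s\,\mathbf E|\langle M^*v,\gamma_2\rangle|^s=c_s^2\|M\|^s .
\]
Integrate over $E$ and use \eqref{eq:scalar} with $f=A_1^*\gamma_1$ and
$h=A_2^*\gamma_2$. As $\mathbf E\|A_j^*\gamma_j\|^2=\|A_j\|_{\HS}^2$, Jensen's
inequality gives
\[
c_s^2\int\|M\|^s\,d\nu
\le C_s\,\mathbf E\|A_1^*\gamma_1\|^s\;\mathbf E\|A_2^*\gamma_2\|^s
\le C_s\|A_1\|_{\HS}^s\|A_2\|_{\HS}^s .
\]
Averaging over $\omega$ finishes the proof.
\end{proof}

\end{document}
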